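\documentclass[12pt]{amsart}
\usepackage[a4paper,left=3cm,right=3cm,height=22cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Mb}{\overline M}
\newcommand{\D}{\mathcal D}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\dd}{\mathrm d}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Fh}{\widehat F}

\begin{document}
\title[Gromov--Witten classes of abelian schemes]{Gromov--Witten classes of abelian schemes: Fourier--Mukai invariance}
\author{Claude}
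\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the generating series of the cohomological Gromov--Witten classes of an abelian scheme converge on the complexified ample cone and determine those of every Fourier--Mukai partner, in all genera. In particular they are quasi-automorphic forms for the Mukai group. They satisfy a holomorphic anomaly equation in each N\'eron--Severi direction. For powers of the universal abelian variety this proves the cohomological form of Oberdieck's Siegel quasimodularity conjecture. The proof uses periods of stable curves, Gaussian Thom forms and Poisson summation.
\end{abstract}
\maketitle

\section{Introduction}
Dijkgraaf in \cite{Dij} and Kaneko and Zagier in \cite{KZ} show that the series counting simply branched covers of an elliptic curve are quasimodular forms. Okounkov and Pandharipande in \cite{OkP} extend this to all Gromov--Witten invariants. Oberdieck and Pixton in \cite{OP} prove it for Gromov--Witten classes, together with a holomorphic anomaly equation of the kind predicted in \cite{BCOV}. For one abelian variety of higher dimension the invariants of non-zero degree vanish, see \cite{BOPY}, but in families they do not. Oberdieck in \cite[Conjectures 1 and 2]{Ob} predicts quasimodularity and an anomaly equation for the universal principally polarized abelian variety, and he proves both in genus two after tautological projection. Genus one is a conjecture of Greer and Lian, whose cohomological form is proved by Yao \cite{Yao} and by Garc\'ia, Greer and Iribar L\'opez \cite{GGI}. These statements concern series in one variable. For the $k$-th power of the universal family, Oberdieck in \cite[Conjecture 3]{Ob} predicts Siegel quasimodular forms of genus $k$, with an anomaly equation which is left unspecified.

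There is a more general expectation behind these conjectures. According to mirror symmetry, a derived equivalence of Calabi--Yau varieties should identify their Gromov--Witten potentials, regarded as functions of all K\"ahler parameters, up to a correction governed by the anomaly equation. Quasimodularity is then the case of an autoequivalence, see \cite{ABK}, and \cite{GLO,Ob} for abelian varieties. In this paper we prove such a statement in cohomology, for all projective abelian schemes over a smooth base and in all genera.

Let $B$ be a connected smooth separated Deligne--Mumford stack of finite type over $\C$, and let $A\to B$ be a projective abelian scheme of relative dimension $r\geq1$. We denote by $L$ the local system of first homology groups and by $J$ the complex structure on $W=L\otimes\R$. The dual $\widehat A$ has lattice $L^\vee$ and complex structure $-J^t$. We identify a two-form $\omega$ on $W$ with the map $x\mapsto\omega(x,\cdot)$. Thus $\NS(A)$ is the group of antisymmetric maps of local systems $L\to L^\vee$ which are complex linear at every point of $B$. The complexified ample cone is
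\[
\D_A=\{\omega\in\NS(A)_\C\mid \kappa(x,Jx)>0\text{ for }x\neq0\},\qquad \kappa:=\im\omega .
\]
For $n\geq1$ and $2g-2+n>0$ the Gromov--Witten potential is
\begin{equation}\label{potential}
F^A_{g,n}(\omega)=\sum_{\beta\in\Hom(\NS(A),\Z)}\exp(2\pi i\beta(\omega))\,[\Mb_{g,n}(A/B,\beta)]^{\rm vir}.
\end{equation}
Here stable maps go to the fibres of $A\to B$, and the virtual class is pushed forward to $H^*(\Mb_{g,n}\times A^n,\C)$. Powers of $A$ are taken over $B$. For $n=0$ the push-forward vanishes because of translations.

An \emph{isometry} from $A$ to another abelian scheme $A'\to B$ is an isomorphism of local systems
\[
\sigma=\begin{pmatrix}a&b\\c&d\end{pmatrix}:L^\vee\oplus L\to L'^\vee\oplus L'
\]
which is complex linear and preserves the quadratic form $(\mu,m)\mapsto\la\mu,m\ra$. If $B$ is a point, these are exactly the maps induced by derived equivalences, see \cite{Pol,Orl,GLO}. We call $A'$ a Fourier--Mukai partner of $A$, and we call the group of isometries of $A$ its Mukai group. We write
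\[
j=c\omega+d:W_\C\to W'_\C,\qquad \sigma\omega=(a\omega+b)(c\omega+d)^{-1},
\]
and we compute $\det j$ in positively oriented bases of $L$ and $L'$.

A local basis $w^a$ of $L^\vee$ gives real coordinates $u^a$ along the fibres of $A$. A differential form on $\Mb_{g,n}\times A^n$ is called \emph{invariant} if its coefficients do not depend on these coordinates. Invariant forms compute the cohomology, with or without compact supports. The substitution $\dd u'=j\,\dd u$ in every factor therefore defines a map $j^*$ in cohomology. An element $R\in\NS(\widehat A)_\C$ is an antisymmetric map $W_\C^\vee\to W_\C$, and it acts by the contraction
\[
\Lambda_R=\tfrac12\sum_{a,b}\la Rw^a,w^b\ra\,\iota_{\partial/\partial u^a}\iota_{\partial/\partial u^b}.
\]
We write $\Lambda_R^{(i)}$ for its action on the $i$-th factor. Let $\vol$ be the invariant volume form of mass one along the fibres of $A$, and let $f_R$ be the pull-back of $\Lambda_R\vol$ by the difference map $A^2\to A$. We denote by $\tr_R$ multiplication by $f_R$ in the last two factors of $A^{n+2}$, followed by integration over these factors. Finally, let
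\[
\iota:M^\partial=\Mb_{g-1,n+2}\sqcup\bigsqcup\Mb_{g_1,I_1\cup\{n+1\}}\times\Mb_{g_2,I_2\cup\{n+2\}}\longrightarrow\Mb_{g,n}
\]
be the gluing map. The union runs over the ordered stable splittings $g=g_1+g_2$, $\{1,\dots,n\}=I_1\sqcup I_2$. We denote by $F^\partial$ the class on $M^\partial\times A^{n+2}$ given by $F^A_{g-1,n+2}$ on the first component and by the product over $B$ of two potentials on each of the others.

\begin{theorem}\label{main}
For every $A\to B$ as above we have:
\begin{enumerate}
\item\label{m1} The series \eqref{potential} converges absolutely on $\D_A$.
\item\label{m2} There are unique functions $\Fh^A_{g,n}(\omega,S)$, holomorphic in $\omega\in\D_A$ and polynomial in $S\in\NS(\widehat A)_\C$, such that $\Fh^A_{g,n}(\omega,0)=F^A_{g,n}(\omega)$ and
\begin{equation}\label{hae}
\partial_R\Fh^A_{g,n}=\iota_*\tr_R\Fh^\partial-2\sum_{i=1}^n\psi_i\,\Lambda_R^{(i)}\Fh^A_{g,n}
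\end{equation}
for all $R$. Here $\partial_R$ is the derivative with respect to $S$ in the direction $R$, the $\psi_i$ are the cotangent classes, and $\Fh^\partial$ is formed in the same way as $F^\partial$. The coefficients of these polynomials are Fourier series supported on those $\beta$ which are non-negative on the ample cone.
\item\label{m3} For every isometry $\sigma$ from $A$ to $A'$,
\begin{equation}\label{law}
\Fh^{A'}_{g,n}(\sigma\omega,\,jSj^t)=(\det j)^{g+n-1}\,(j^{-1})^*\,\Fh^A_{g,n}\Big(\omega,\,S-\frac{j^{-1}c}{4\pi i}\Big).
\end{equation}
In particular the potentials of $A$ determine those of $A'$.
\item\label{m4} The nearly holomorphic function $\Fh^A_{g,n}(\omega,\kappa^{-1}/8\pi)$ is automorphic for the Mukai group, with automorphy factor $(\det j)^{g+n-1}(j^{-1})^*$.
\end{enumerate}
\end{theorem}

For example, one can take $A'=\widehat A$ and let $\sigma$ exchange the two summands. Then \eqref{law} computes the potentials of the dual abelian scheme at $\omega^{-1}$.

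\begin{cor}\label{siegel}
Let $A$ be the $k$-th power of the universal abelian variety over $\mathcal A_h$. For $\gamma\in H^*(A^n)$ let $C_g(\gamma)$ be the push-forward of $\gamma\cup F^A_{g,n}$ to $\Mb_{g,n}\times\mathcal A_h$. Then $C_g$ is a vector-valued Siegel quasimodular form of genus $k$, with anomaly equation \eqref{hae}. Its nearly holomorphic completion satisfies
\[
C_g^*(\gamma)\big((a\tau+b)(c\tau+d)^{-1}\big)=\det(c\tau+d)^{h(2g-2)}\,C_g^*\big((c\tau+d)^*\gamma\big)(\tau)
\]
for all elements of $\mathrm{Sp}(2k,\Z)$. Thus \cite[Conjecture 3]{Ob} holds in cohomology for all $g,h,k$.
\end{cor}

The conjectures of \cite{Ob} are stated in Chow groups. We prove only their images in cohomology.

The proof occupies \S\ref{s2}--\S\ref{s6}. In \S\ref{s2} we collect the linear algebra of isometries. In \S\ref{s3} we describe stable maps as the zeros of a section which is linear in their periods. In \S\ref{s4} we construct a Thom form from the Gauss--Manin connection of the curve and truncate it near the nodal curves. This represents the potential by a theta series. In \S\ref{s5} Poisson summation turns the theta series into a sum over copies of $L^\vee\oplus L$, whose terms are permuted by isometries. One effect of the truncation survives when it is removed, and in \S\ref{s6} this gives the anomaly. In \S\ref{s7} we prove Corollary \ref{siegel} and compare our formulas with known ones.

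Several of these tools are due to others. Theta series of this kind were introduced by Kudla and Millson \cite{KM}, and Greer and Lian \cite{GL} apply them to homomorphisms of abelian varieties. Their relation to the forms of Mathai and Quillen \cite{MQ} is explained in \cite{Gar,Bra}. Poisson summation near a boundary is used in \cite{Bor,FM,EGT}. The sum over $L^\vee\oplus L$ is the sum over momenta and windings by which physicists derive T-duality, see \cite{GPR}.

\section{Isometries and the ample cone}\label{s2}
We write $\la\ ,\ \ra$ for the pairing between $W$ and $W^\vee$ in either order. All bilinear forms are extended to tuples of vectors by summation. For $\omega\in\D_A$ and $\nu=(\mu,m)\in L^\vee\oplus L$ we put
\begin{equation}\label{pv}
p=\mu-\omega m\in W^\vee_\C,\qquad v=\kappa^{-1}\bar p=\kappa^{-1}p+2im\in W_\C .
\end{equation}

\begin{prop}\label{isom}
Let $\sigma$ be an isometry from $A$ to $A'$ and let $\omega\in\D_A$. Then $j$ is a flat isomorphism commuting with the complex structures, and $\omega'=\sigma\omega$ lies in $\D_{A'}$. The quantities attached to $\omega'$ and $\sigma\nu$ satisfy
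\begin{equation}\label{cov}
p'=j^{-t}p,\qquad v'=jv,\qquad j^{-1}\kappa'^{-1}j^{-t}=\kappa^{-1}-2i\,j^{-1}c .
\end{equation}
For fixed $\omega$, the elements $j^{-1}c$ with $\sigma$ in the Mukai group are Zariski dense in $\NS(\widehat A)_\C$.
\end{prop}
\begin{proof}
Consider the bilinear form $((\mu,m),(\mu',m'))=\la\mu,m'\ra+\la\mu',m\ra$ and the vectors $\gamma_\omega(x)=(\omega x,x)$. We have
\[
(\gamma_\omega x,\gamma_\omega y)=0,\qquad(\gamma_\omega x,\gamma_{\bar\omega}y)=2i\kappa(x,y),\qquad(\nu,\gamma_\omega x)=\la p,x\ra .
\]
The Hermitian form $(z,J\bar z)/2i$ is therefore positive on the graph of $\omega$, and it is zero on $W_\C^\vee$. Hence the image of this graph under $\sigma$ does not meet $W'^\vee_\C$ outside the origin. This means that $j$ is invertible, and then $\sigma\gamma_\omega(x)=\gamma_{\omega'}(jx)$. The map $\omega'$ belongs to $\Hom(A',\widehat A')_\C$ and its graph is isotropic and positive. So $\omega'\in\D_{A'}$.

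The displayed identities now give $p=j^tp'$ and $\kappa=\bar j^{\,t}\kappa'j$. Thus $\kappa'^{-1}=j\kappa^{-1}\bar j^{\,t}$, which gives $v'=jv$. Conjugating, we get $\kappa'^{-1}=\bar j\kappa^{-1}j^t$. Since $\bar j=j-2ic\kappa$, this is the last formula of \eqref{cov}. It shows in particular that $j^{-1}c$ is antisymmetric.

Every $c\in\NS(\widehat A)$ gives an isometry with $a=d=1$ and $b=0$. The map $c\mapsto(1+c\omega)^{-1}c$ is birational on $\NS(\widehat A)_\C$, and a lattice is Zariski dense. This proves the last assertion.
\end{proof}

\section{Stable maps and periods}\label{s3}
We treat smooth stacks as orbifolds. All estimates are uniform on compact subsets of $B$. The letter $\varepsilon$ denotes a positive constant which may change from line to line.

\subsection{The period matrix near a nodal curve}
Put $G=g+n-1$ and $\mathcal M=\Mb_{G,2}$, with Hodge bundle $\mathbb E$. The two markings serve only for stability. A chart of $\mathcal M$ is a polydisc with one coordinate $t_e$ for each node $e$ of its central curve, and some further coordinates. We write
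\[
z_e=x_e+iy_e=\frac{\log t_e}{2\pi i}.
\]
On the smooth curves of the chart we choose a symplectic homology basis whose $A$-cycles span a subgroup containing all the vanishing cycles. Let $\delta_e\in\Z^G$ be the coordinates of the vanishing cycle of $e$. The normalized differentials extend to a frame of $\mathbb E$, and the period matrix is
\begin{equation}\label{period}
Z=X+iY=Z_0+\sum_ez_e\,\delta_e\delta_e^t
\end{equation}
with $Z_0$ holomorphic, see \cite[Chapter III]{Fay}. At the centre, $\im Z_0$ is positive definite on the common kernel of the $\delta_e^t$, where it is the imaginary part of the period matrix of the normalization. After shrinking the chart we therefore have
\begin{equation}\label{pos}
\im Z_0+\sum_e\eta_e\,\delta_e\delta_e^t\geq\varepsilon\Big(1+\sum_e\eta_e\,\delta_e\delta_e^t\Big)
\end{equation}
for all sufficiently large real numbers $\eta_e$, including $\eta_e=y_e$.

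We consider the holomorphic vector bundle
\[
V=\mathbb E^\vee\otimes_\C\Lie(A)
\]
on $\mathcal M\times B$. In a chart it is identified, as a real bundle, with $W^G$. The matrix $Z$ acts on $W^G$ as $X+YJ$, and $\dd Z$ will include the derivative of $J$. For a $G$-tuple $w$ we put $w_e=\sum_a\delta_{e,a}w_a$.

\subsection{Maps with jumps}
Fix a line $\PP^1$ with $n+2$ marked points. Gluing the first $n$ of them to the markings of a curve gives a map $\Mb_{g,n}\to\mathcal M$. We consider two cases:
\[
(M,E)=(\Mb_{g,n},\{1,\dots,n\})\quad\text{or}\quad(M,E)=(M^\partial,\{0,1,\dots,n\}).
\]
Here $1,\dots,n$ are the nodes on $\PP^1$, and $0$ is the node created by $\iota$. Let $C$ be the glued curve of genus $G$, and let $\widetilde C$ be its normalization at the nodes in $E$.

An abelian variety contains no rational curve, so the domain of a stable map is already stable. Hence the stable maps lying over $M$ are the holomorphic maps $\widetilde C\to A_b$ which vanish on $\PP^1$. Let $K_\beta$ be their moduli space in degree $\beta$. The jump of such a map at a node in $E$ is the difference of its two values there. The jumps define a proper morphism
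\[
K_\beta\to N:=M\times A^E .
\]
For $e=1,\dots,n$ the jump is the usual evaluation, and for $e=0$ it is the difference of the last two evaluations.

Given a point of $N$, consider continuous maps $\Phi:\widetilde C\to A_b$ which are smooth on each branch and have the prescribed jumps. The linear form
\[
s(\Phi):\varpi\mapsto\int_{\widetilde C}\varpi\wedge\dd\Phi,\qquad\varpi\in H^0(C,\omega_C),
\]
is an element of $V$. By Stokes' theorem it depends only on the homotopy class of $\Phi$ among such maps. These classes form a torsor under $H^1(C,L_b)$. In a chart they are labelled by their $A$- and $B$-periods $(m,l)\in L^G\times L^G$, subject to $m_e=0$ for all nodes $e$ of $C$. Riemann's bilinear relations give
\begin{equation}\label{section}
s=l+u-Zm,\qquad u:=\sum_{e\in E}\delta_e\,u^{(e)},\qquad\int_{\widetilde C}\Phi^*\omega=\omega(m,l).
\end{equation}
Here $u^{(e)}\in W$ is a local lift of the jump, and $\delta_e$ is suitably oriented for $e\in E$. A term of \eqref{period} with $m_e=0$ does not contribute to $Zm$. On $N$ we always omit the terms with $e\in E$ from $Z$.

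The homotopy classes of degree $\beta$ form a space $\mathcal L_\beta$ which is locally isomorphic to $N$. Its sheet $(m,l)$ is defined where $t_e\neq0$ for all $e$ with $m_e\neq0$. By \eqref{section}, $s$ is a holomorphic section of $V$ over $\mathcal L_\beta$.

\begin{prop}\label{euler}
The complex space $K_\beta$ is the zero scheme of $s$ in $\mathcal L_\beta$. The homology class of $[K_\beta]^{\rm vir}$ is Poincar\'e dual to the pull-back by $s$ of the Thom class of $V$.
\end{prop}
\begin{proof}
Under Serre duality $V=H^1(C,\mathcal O)\otimes\Lie(A)$, and $s(\Phi)$ is the class of $\bar\partial\Phi$ up to a constant factor. So $s(\Phi)=0$ if and only if $\Phi$ can be corrected to a holomorphic map with the same jumps. This map is unique if we ask that it vanish on $\PP^1$.

To compare the scheme structures, take a holomorphic map $\Phi_0$ and a small neighbourhood $O$ of its image in $N$. Cover the universal curve over $O$ by small open sets whose overlaps avoid the nodes. Extend $\Phi_0$ to holomorphic maps $\Phi_\alpha$ on these sets, with the jumps prescribed by the point of $O$. The differences $\Phi_\alpha-\Phi_{\alpha'}$ are close to zero, so their logarithms form a cocycle and define a section of $V$ over $O$. Since $H^1(C,\mathcal O)$ commutes with base change, $\Phi_0$ extends over a germ of complex space mapping to $O$ exactly when this section pulls back to zero. Gluing the $\Phi_\alpha$ by a partition of unity shows that the section is a non-zero constant multiple of $s$.

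The usual obstruction theory of $K_\beta$ over $M\times B$ is given by $R\Gamma(\widetilde C,\mathcal O(-x))\otimes\Lie(A)$, where $x$ is a marking on $\PP^1$. By the sequence
\[
0\to\mathcal O_C(-x)\to\mathcal O_{\widetilde C}(-x)\to\C^E\to0,
\]
the induced obstruction theory over $N$ is $V[-1]$. Hence the virtual class \cite{BF} is the intersection of the normal cone of the unramified map $K_\beta\to N$ with the zero section of $V$. It is the component of the expected dimension of $c(V)$ times the Segre class of this cone \cite[Proposition 6.1]{Ful}, and so it does not depend on the embedding of the cone in $V$. On the other hand, the graphs of $\lambda s$ converge to the same cone as analytic cycles when $\lambda\to\infty$, as in \cite[Remark 5.1.1]{Ful}. Capping with the Thom class gives the assertion.
\end{proof}

\section{Thom forms}\label{s4}
\subsection{Gaussian Thom forms}
We recall the construction of \cite{MQ}, in the Fourier form used in \cite{CMR}. Consider an oriented real vector bundle of even rank, with fibre coordinates $s^a$ in a local oriented frame. We introduce dual real variables $p_a$ and dual odd variables $\xi_a$. The $\xi_a$ anticommute with each other and with one-forms. The derivation
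\[
Q=\dd+\sum_ap_a\frac{\partial}{\partial\xi_a}
\]
has square zero. A change of frame acts by $\xi'=P\xi$ and $p'=Q\xi'=Pp+(\dd P)\xi$. By a \emph{Thom datum} we mean a globally defined expression
\[
\Psi=\la Hp,\xi\ra+\sum_{a,b}\alpha^{ab}\xi_a\xi_b ,
\]
where $H$ is symmetric and positive definite and the $\alpha^{ab}$ are one-forms on the base. It defines a form on the total space,
\begin{equation}\label{thom}
U=\int\dd p\int\dd\xi\ \exp Q\big(2\pi i\la s,\xi\ra-\pi\Psi\big).
\end{equation}
Here $\int\dd\xi$ extracts the coefficient of top degree in $\xi$. We normalize it so that it takes $\exp(2\pi i\la\dd s,\xi\ra)$ to $\dd s^1\wedge\dd s^2\wedge\cdots$.

The form $U$ does not depend on the frame, because a nilpotent translation of $p$ does not change the integral and the two Jacobians cancel. It is closed, because the integrand is $Q$-closed and $\int\dd\xi$ kills derivatives in $\xi$. It is a polynomial in $s$ and $\dd s$ times $\exp(-\pi\la H^{-1}s,s\ra)$. By Fourier inversion its integral over a fibre is one.

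\subsection{The datum given by the Gauss--Manin connection}
Fix $\omega\in\D_A$. Over the smooth curves we have the canonical real linear map
\[
H^1(C,\R)\otimes W\to V,\qquad(m,l)\mapsto l-Zm .
\]
Its transpose sends $\xi$ to $\zeta=(-Z^t\xi,\xi)$. The bundle $H_1(C,\R)\otimes W^\vee$ has the flat symmetric form
\[
(\zeta,\zeta')=\la\kappa^{-1}\zeta_1,\zeta_2'\ra+\la\kappa^{-1}\zeta_1',\zeta_2\ra,
\]
which is the product of the intersection form and $\kappa^{-1}$. Therefore $\Psi=\frac12(\zeta,Q\zeta)$ does not depend on the homology basis. We have $\kappa^{-1}Z^t=(X-YJ)\kappa^{-1}$. Moreover $X\kappa^{-1}$ is antisymmetric, while $YJ\kappa^{-1}$ is symmetric and positive definite. It follows that
\begin{align}
\Psi&=\la YJ\kappa^{-1}p,\xi\ra-\tfrac12\la\dd X\,\kappa^{-1}\xi,\xi\ra,\label{Psi}\\
Q\Psi&=\la Z\kappa^{-1}p,p\ra+\la\dd Z\,\kappa^{-1}p,\xi\ra.\label{QPsi}
\end{align}
So $\Psi$ is a Thom datum over the smooth curves. For an antisymmetric $R$ we put
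\[
[R]_e=\tfrac12\la R\xi_e,\xi_e\ra .
\]
By \eqref{period}, the singular part of $\Psi$ along $t_e=0$ is
\begin{equation}\label{sing}
y_e\la J\kappa^{-1}p_e,\xi_e\ra-\dd x_e\,[\kappa^{-1}]_e .
\end{equation}
Near this branch of the boundary, $\xi_e$ and $p_e=Q\xi_e$ are intrinsic up to a common sign. Indeed $\delta_e$ is the section of $\mathbb E^\vee$ given by integration over the vanishing cycle.

\subsection{Truncation}
Take a tubular neighbourhood of the normalization of the boundary of $\mathcal M$. It maps to $\mathcal M$ by a local diffeomorphism. By a partition of unity we choose, off its zero section, a function $\tilde y$ and a one-form $\alpha$ such that $\tilde y-y_e$ and $\alpha-\dd x_e$ extend smoothly in every chart. We write $\tilde y_e$ and $\alpha_e$ for their values on the sheet belonging to the branch $e$. Let $\chi$ be a smooth non-decreasing function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For large $T$ put
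\[
\chi_e=\chi(\tilde y_e-T),\qquad\rho_e=\int_{-\infty}^{\tilde y_e-T}\chi,\qquad\vartheta_e=-\dd(\chi_e\alpha_e).
\]
The form $\vartheta_e$ is smooth and closed, and it is supported in $\tilde y_e\geq T$. By Stokes' theorem its integral over a transversal disc is one. So it is a Thom form of the branch $e$. We define
\begin{equation}\label{trunc}
\Psi^T=\Psi-\sum_e\Big(\rho_e\la J\kappa^{-1}p_e,\xi_e\ra-\chi_e\alpha_e[\kappa^{-1}]_e\Big).
\end{equation}
By \eqref{sing} this is smooth on all of $\mathcal M\times B$. Its matrix $H$ is $Y^TJ\kappa^{-1}$, where by \eqref{pos}
\begin{equation}\label{YT}
Y^T:=Y-\sum_e\rho_e\delta_e\delta_e^t\geq\varepsilon\Big(1+\sum_e\min(y_e,T)\,\delta_e\delta_e^t\Big),
\end{equation}
with $\varepsilon$ independent of $T$. Hence $\Psi^T$ is a Thom datum. We denote its Thom form by $U^T$.

\subsection{The theta series}
From now on $N=\Mb_{g,n}\times A^n$ and $E=\{1,\dots,n\}$. A \emph{test form} is a closed invariant form $\varphi$ on $N$ with compact support. Off the boundary we define
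\begin{equation}\label{theta}
\theta^T(\omega)=\sum_{(m,l)}\exp(2\pi i\,\omega(m,l))\,s^*U^T ,
\end{equation}
where $m_e=0$ for $e\in E$. This is a sum over the sheets of all the $\mathcal L_\beta$, so it does not depend on the chart.

We need a variant near the boundary. Let $\mathcal N$ be a tubular neighbourhood of $M^\partial$, mapping to $\Mb_{g,n}$ by a local diffeomorphism. For large $T$ the form $\vartheta_0$ has compact support in $\mathcal N$. On $\mathcal N\times A^{n+1}$ we define $\theta^T_\partial$ by \eqref{theta}, but we keep only the terms with $m_0=0$, and we add $\delta_0u^{(0)}$ to $s$. Here $u^{(0)}$ is the coordinate of the last factor. Changing $u^{(0)}$ by a period permutes the terms.

\begin{prop}\label{rep}
The series \eqref{potential} converges absolutely. For every test form $\varphi$ and all large $T$,
\begin{align}
\int_N\theta^T\wedge\varphi&=\int_NF^A_{g,n}(\omega)\wedge\varphi,\label{rep1}\\
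\int_{\mathcal N\times A^{n+1}}\vartheta_0\wedge\theta^T_\partial\wedge\varphi\wedge\Lambda_R\vol&=\int_N\iota_*\tr_RF^\partial(\omega)\wedge\varphi,\label{rep2}
\end{align}
where $\vol$ refers to the last factor.
\end{prop}
\begin{proof}
In a chart we expand forms in $\dd x_e,\dd y_e$, for $e\notin E$, and in the differentials of the other coordinates. Call a form \emph{tame} if the coefficient of each monomial is $O(\exp(-\varepsilon\sum y_e))$, the sum being over those $e$ for which $\dd x_e$ or $\dd y_e$ occurs in the monomial. Smooth forms and products of tame forms are tame. A tame form of top degree is integrable. If a form and its differential are tame, then Stokes' theorem has no boundary term, since an integral over a level set of $y_e$ involves $\dd x_e$.

Put $a^2=\kappa(m,YJm)$ and $b^2=\la H^{-1}s,s\ra$, with $a,b\geq0$. By \eqref{section} we have $\kappa(m,l)=a^2+\kappa(m,s)$. Since $\kappa(m,Y^TJm)\leq a^2$, the Cauchy--Schwarz inequality gives $|\kappa(m,s)|\leq ab$. So the exponential factor of a term of \eqref{theta} has absolute value at most
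\begin{equation}\label{gauss}
\exp\big(-\pi(2a^2-2ab+b^2)\big)\leq\exp\big(-\tfrac\pi3(a^2+b^2)\big).
\end{equation}
By \eqref{pos}, $a^2\geq\varepsilon(|m|^2+\sum y_e|m_e|^2)$. For fixed $T$, $b$ is comparable with the Euclidean norm of $s$. The quantities $y_e,\dd x_e,\dd y_e$ enter $\dd s$, other than through smooth forms, only when $m_e\neq0$. Thus the series converges absolutely to a tame form, and it may be integrated term by term.

Let $\mathcal R$ be the radial vector field of $V$. Off the zero section, $U^T$ is the differential of $-\int_1^\infty\lambda^*(\iota_{\mathcal R}U^T)\,\dd\lambda/\lambda$. Cutting off this primitive near the zero section, we obtain
\[
U^T=U_0+\dd U_1 .
\]
Here $U_0$ is a Thom form supported in $b\leq1$, and $U_1$ is bounded by a polynomial times $\exp(-\pi b^2)$. Now sum over the sheets of one degree $\beta$. By \eqref{gauss}, the sum of the $s^*U_1$ and its differential are tame, so they contribute nothing. The sum of the $s^*U_0$ is locally finite and smooth on all of $N$. Indeed $b\leq1$ and $\kappa(m,l)=\beta(\kappa)$ bound $a$. They therefore bound $m$, the $y_e$ with $m_e\neq0$, and then $l$, once we take $0\leq x_e\leq1$. By Proposition \ref{euler} this smooth form represents the push-forward of $[K_\beta]^{\rm vir}$. Summing over $\beta$ proves \eqref{rep1}. It also proves absolute convergence, by Poincar\'e duality.

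The same argument replaces the part of degree $\beta$ of $\theta_\partial^T$ by a smooth closed form. Since $\vartheta_0$ is a Thom form, the left side of \eqref{rep2} becomes an integral over $M^\partial\times A^{n+1}$. There we apply Proposition \ref{euler} in its second case. The resulting class is the push-forward of $F^\partial$ by the difference of the last two factors. This gives \eqref{rep2}.
\end{proof}

\section{Poisson summation}\label{s5}
\subsection{The dual series}
For $S\in\NS(\widehat A)_\C$, let $\theta^T(\omega,S)$ be the series \eqref{theta} with the factor
\[
\exp\Big(-8\pi^2\sum_e\vartheta_e[S]_e\Big)
\]
inserted in the integrand of \eqref{thom}. The sum runs over all branches, including those in $E$. The result is a polynomial in $S$ of degree at most $rG$, with constant term $\theta^T(\omega)$.

If $f$ is a polynomial times a Gaussian, then a shift of contour and the Poisson formula give
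\[
\sum_{l\in L^G}\int\exp\big(2\pi i\la p+\omega m,l\ra\big)f(p)\,\dd p=\sum_{\mu\in(L^\vee)^G}f(\mu-\omega m).
\]
In a chart we therefore have
\begin{equation}\label{dual}
\theta^T(\omega,S)=\sum_{\nu=(\mu,m)}\int\dd\xi\,\exp\Big(Q\big(2\pi i\la u-Zm,\xi\ra-\pi\Psi^T\big)-8\pi^2\sum_e\vartheta_e[S]_e\Big),
\end{equation}
where we substitute $p=\mu-\omega m$ after applying $Q$. A term depends on the jumps through the character $\prod_{e\in E}\exp(2\pi i\la u^{(e)},\mu_e\ra)$. Against an invariant form, only the terms with $\nu_e=0$ for all $e\in E$ contribute. From now on we keep only these terms.

Let us compute the exponent. By \eqref{QPsi} and \eqref{pv}, the part coming from $\Psi$ is
\[
Q\big(2\pi i\la u-Zm,\xi\ra-\pi\Psi\big)=-\pi\la Zv,p\ra+\la2\pi i\,\dd u-\pi\,\dd Z\,v,\xi\ra .
\]
The summand $e$ of \eqref{trunc} adds $\pi\vartheta_e[\kappa^{-1}]_e$, together with terms which vanish if $p_e=0$ or $\tilde y_e\leq T$. If we discard the latter, we obtain the series
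\begin{multline}\label{model}
\Theta^T_A(\omega,S)=\sum_\nu\int\dd\xi\,\exp\Big(-\pi\la Zv,p\ra+\la2\pi i\,\dd u-\pi\,\dd Z\,v,\xi\ra\\
+\sum_e\vartheta_e\,[\pi\kappa^{-1}-8\pi^2S]_e\Big).
\end{multline}
Its scalar exponent is
\begin{equation}\label{scalar}
-\pi\la Zv,p\ra=-2\pi i\la Xm,\mu\ra-\pi\la YJ\kappa^{-1}\bar p,p\ra .
\end{equation}
So every term is periodic in the $x_e$. We patch the local series \eqref{model} by a fixed partition of unity on $\Mb_{g,n}$, and we use the same symbol for the resulting invariant form.

\subsection{Removing the truncation}
Call a term $\nu$ \emph{remote} at a point of $N$ if there is a branch $e$ with $\nu_e\neq0$ and $\tilde y_e>T$ at that point. The terms of \eqref{dual} and \eqref{model} agree wherever they are not remote.

\begin{prop}\label{remote}
Fix $\omega$ and a smooth invariant form $\varphi$ with compact support. After multiplication by $\varphi$, both \eqref{dual} and \eqref{model} are absolutely integrable term by term. The remote terms contribute $O(\exp(-\varepsilon T))$ to each coefficient of the polynomial in $S$. In particular
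\[
\lim_{T\to\infty}\int_N\big(\theta^T(\omega,S)-\Theta_A^T(\omega,S)\big)\wedge\varphi=0 .
\]
\end{prop}
\begin{proof}
The map $\nu\mapsto p$ is a real linear isomorphism, and $\im p=-\kappa m$. The scalar exponent of \eqref{dual} is \eqref{scalar} plus $\pi\sum\rho_e\la J\kappa^{-1}p_e,p_e\ra$. Its real part is
\[
-\pi\la Y^TJ\kappa^{-1}\bar p,p\ra-2\pi\sum_e\rho_e\,\kappa(m_e,Jm_e).
\]
For a term of \eqref{dual} put $y'_e=y_e$ if $m_e\neq0$, and $y_e'=\min(y_e,T)$ otherwise. For a term of \eqref{model} put $y'_e=y_e$. By \eqref{pos} and \eqref{YT}, in both series the scalar factor of the term $\nu$ is
\begin{equation}\label{bound}
O\Big(\exp\Big(-\varepsilon|\nu|^2-\varepsilon\sum_{\nu_e\neq0}y'_e\Big)\Big),
\end{equation}
uniformly in $T$.

The rest of the exponent is nilpotent. Its coefficients are bounded by a fixed polynomial in $T$, $|\nu|$ and the $y'_e$ with $\nu_e\neq0$. A monomial of top degree contains $\dd y_e$ for every branch $e\notin E$ of the chart, and $\dd y_e$ has three possible sources:
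\begin{itemize}
\item a smooth form independent of $T$, where its coefficient is $O(\exp(-2\pi y_e))$;
\item the truncated quantities $\dd(y_e-\rho_e)$ and $\dd\chi_e$, where, apart from such smooth forms, its coefficient is supported in $\tilde y_e\leq T+1$;
\item the expression $\dd Z\,m$ in \eqref{dual} or $\dd Z\,v$ in \eqref{model}, where, again apart from smooth forms, it occurs only if $\nu_e\neq0$ and $y'_e=y_e$.
\end{itemize}
Using half of the exponent in \eqref{bound}, we see that the integrals over the $y_e$ and the sum over $\nu$ converge, with a bound polynomial in $T$. For a remote term the other half gives a factor $O(\exp(-\varepsilon T))$.
\end{proof}

\subsection{The action of an isometry}
\begin{prop}\label{exact}
For every isometry $\sigma$ from $A$ to $A'$ and all large $T$,
\[
\Theta^T_{A'}(\sigma\omega,\,jSj^t)=(\det j)^G\,(j^{-1})^*\,\Theta^T_A\Big(\omega,\,S-\frac{j^{-1}c}{4\pi i}\Big).
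\]
\end{prop}
\begin{proof}
We compare the term $\sigma\nu$ on the left with the term $\nu$ on the right. The conditions $\nu_e=0$ are preserved. Since $j$ is flat and commutes with $J$, it commutes with $Z$ and $\dd Z$. By \eqref{cov} the scalar exponents agree. Write $\xi'$ for the odd variables of $A'$ and put $\xi=j^t\xi'$. The part of the exponent which is linear in $\xi'$ becomes $\la2\pi i\,j^{-1}\dd u'-\pi\,\dd Z\,v,\xi\ra$. In the quadratic part, \eqref{cov} gives
\[
j^{-1}\big(\pi\kappa'^{-1}-8\pi^2jSj^t\big)j^{-t}=\pi\kappa^{-1}-8\pi^2\Big(S-\frac{j^{-1}c}{4\pi i}\Big).
\]
Finally $\int\dd\xi'=(\det j)^G\int\dd\xi$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}
Part \ref{m1} is contained in Proposition \ref{rep}. A Fourier series which converges absolutely on a tube domain converges locally uniformly, so $F^A_{g,n}$ is holomorphic. We drop the indices $g,n$.

\subsection{The functional equation}
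We say that a family of forms depending on $T$ \emph{tends to} a cohomology class if its integrals against all test forms converge to those of the class. The operators $j^*$ preserve this notion. By Propositions \ref{rep} and \ref{remote}, $\Theta^T_A(\omega,0)$ tends to $F^A(\omega)$.

For $\sigma$ in the Mukai group put $S_\sigma=-j^{-1}c/4\pi i$. By Proposition \ref{exact}, $\Theta_A^T(\omega,S_\sigma)$ tends to $(\det j)^{-G}j^*F^A(\sigma\omega)$. The points $S_\sigma$ are Zariski dense by Proposition \ref{isom}. So finitely many of them form an interpolation set for polynomials of degree at most $rG$, and the same $\sigma$ work for all nearby $\omega$. By interpolation, $\Theta^T_A(\omega,S)$ tends coefficient by coefficient to a polynomial $\Fh^A(\omega,S)$ which is holomorphic in $\omega$. By Proposition \ref{remote}, $\theta^T(\omega,S)$ tends to the same polynomial.

Passing to the limit in Proposition \ref{exact}, now for any isometry, gives \eqref{law}. Part \ref{m4} follows from \eqref{law} and the last formula of \eqref{cov}.

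\subsection{The anomaly equation}
We first prove \eqref{hae} at $S=0$. The derivative $\partial_R\theta^T(\omega,0)$ is a sum over the branches $e$. The summand $e$ is $\vartheta_e$ times the series \eqref{theta} with $-8\pi^2[R]_e$ inserted in the integrand. Two contractions give
\begin{equation}\label{contract}
-8\pi^2[R]_e\,\exp\big(2\pi i\la\dd u^{(e)},\xi_e\ra\big)=2\Lambda_R^{(e)}\exp\big(2\pi i\la\dd u^{(e)},\xi_e\ra\big).
\end{equation}
We also use that $\Lambda_R$ is self-adjoint for the integration pairing and preserves test forms.

Let $e=i\in E$. By \eqref{contract} the summand is $2\vartheta_i\wedge\Lambda_R^{(i)}\theta^T$. The restriction of $\vartheta_i$ to $\Mb_{g,n}$ is independent of $T$ and represents the first Chern class of the normal bundle of the branch. This class is $-\psi_i$, since the pointed line $\PP^1$ is fixed. By \eqref{rep1} the summand tends to $-2\psi_i\Lambda^{(i)}_RF^A$.

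The remaining branches are those of the boundary of $\Mb_{g,n}$. Each of them is covered twice by $M^\partial$. Their total contribution is therefore one half of an integral over $\mathcal N\times A^n$, with $e=0$. On the support of $\vartheta_0$ the terms with $\nu_0\neq0$ are remote. We may drop them by the estimate in the proof of Proposition \ref{remote}.

Now apply the Poisson formula to $\theta^T_\partial$. We get the terms of \eqref{dual} with $S=0$ and $m_0=0$, multiplied by
\[
\exp\big(2\pi i\la u^{(0)},\mu_0\ra+2\pi i\la\dd u^{(0)},\xi_0\ra\big).
\]
Multiplication by $\vol$ and integration over the last factor set $\dd u^{(0)}=0$ and select the terms with $\mu_0=0$. By \eqref{contract}, the contribution of the remaining branches is thus, up to $o(1)$,
\[
\int\vartheta_0\wedge\Lambda_R^{(0)}\theta^T_\partial\wedge\varphi\wedge\vol=\int\vartheta_0\wedge\theta^T_\partial\wedge\varphi\wedge\Lambda_R\vol .
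\]
By \eqref{rep2} this is the first term on the right of \eqref{hae}. Hence \eqref{hae} holds at $S=0$, for all $\omega$ and $R$.

Next we apply this identity at the point $\sigma\omega$ and in the direction $jRj^t$, with $\sigma$ in the Mukai group. We have
\[
\Lambda_{jRj^t}(j^{-1})^*=(j^{-1})^*\Lambda_R,\qquad\tr_{jRj^t}(j^{-1})^*=(\det j)^{-1}(j^{-1})^*\tr_R .
\]
On every component of $M^\partial$, the class $\Fh^\partial$ satisfies \eqref{law} with exponent $G+1$. Therefore both sides acquire the same factor $(\det j)^G(j^{-1})^*$, and we obtain \eqref{hae} at $(\omega,S_\sigma)$. By Zariski density it holds for all $S$.

Equation \eqref{hae} expresses the coefficients of a given degree in $S$ through coefficients of lower degree. This proves uniqueness. By induction it also proves the assertion on Fourier expansions, since the degrees of stable maps are non-negative on the ample cone. \qed

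\section{Compatibility with Oberdieck's conjectures and computations}\label{s7}
\subsection{Proof of Corollary \ref{siegel}}
Let $\theta$ be the principal polarization of the universal abelian variety. The only endomorphisms of this family are the integers. So for its $k$-th power, $\D_A$ consists of the forms $\tau\otimes\theta$ with $\tau$ in the Siegel domain of genus $k$. Likewise $\NS(\widehat A)_\C$ consists of the maps $S\otimes\theta^{-1}$ with $S$ a symmetric $k\times k$ matrix. An element of $\mathrm{Sp}(2k,\Z)$ with blocks $a,b,c,d$ gives the isometry
\[
\sigma=\begin{pmatrix}a\otimes1&b\otimes\theta\\c\otimes\theta^{-1}&d\otimes1\end{pmatrix},\qquad j=(c\tau+d)\otimes1,\qquad\det j=\det(c\tau+d)^{2h}.
\]
For integration over the fibres of $A^n$ we have
\[
\int\gamma\cup(j^{-1})^*F=(\det j)^{-n}\int j^*\gamma\cup F .
\]
The corollary now follows from Theorem \ref{main}. \qed

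The case $k=1$ is a check on our constants. Let $G_2=-\frac1{24}+\sum_{m\geq1}\sigma_1(m)q^m$. Its modular completion is $G_2+1/(8\pi\im\tau)$, so $\partial_{\theta^{-1}}$ is $d/dG_2$. The operator $\Lambda_{\theta^{-1}}$ is the dual Lefschetz operator, and $f_{\theta^{-1}}$ is the pull-back of $\theta^{h-1}/(h-1)!$ by the difference map. Thus \eqref{hae} agrees term by term with \cite[Conjecture 2]{Ob}, and for an elliptic curve with \cite[Theorem 3]{OP}.

\subsection{Holomorphic automorphic forms}
\begin{prop}\label{holo}
If $1\leq g<r$, then $F^A_{g,1}$ takes values in $H^{2rg}(\Mb_{g,1}\times B,\C)$, and
\[
F^{A'}_{g,1}(\sigma\omega)=(\det j)^g\,F^A_{g,1}(\omega)
\]
for every isometry $\sigma$ from $A$ to $A'$.
\end{prop}
\begin{proof}
By translation, every potential with one marking is pulled back from the product of the moduli of curves with $B$. So $j^*$ fixes it and $\Lambda_R$ kills it. In a separating term of \eqref{hae}, one of the two factors has only one marking. Such a term vanishes, because $f_R$ has degree $2r-2$ and cannot be integrated over a fibre of dimension $2r$.

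The remaining term contains the pull-back of $\Lambda_R\vol$ by $\Phi(x)-\Phi(x')$, where $\Phi$ is a map from a connected curve of genus $g-1$. This difference lies in the abelian subvariety generated by the curve. Near a general point of any subvariety of the moduli space, that subvariety is a constant subtorus in the coordinates $u$. Its real dimension is at most $2g-2<2r-2$, so the pull-back is zero. Hence $\partial_R\Fh^A_{g,1}$ vanishes at $S=0$ for all $\omega$. By \eqref{law} it vanishes at all the points $S_\sigma$, and therefore identically.
\end{proof}

For the universal family and $g=2$ we get a modular form of weight $4h$ when $h\geq3$. This agrees with the explicit formula for its tautological projection in \cite{Ob}. For $g=1$ and $r=2$ the constant term is the Euler class of $V$, and its push-forward to $B$ is $\lambda_1/24$, where $\lambda_1$ is the first Chern class of the Hodge bundle of $A$. This is non-zero if $B$ contains a complete curve over which $A$ is not isotrivial. Over a Hilbert modular surface we obtain in this way a non-zero Hilbert modular form of weight $(2,2)$. Over a compact Shimura curve of abelian surfaces with quaternionic multiplication we obtain a non-zero automorphic form in three variables.

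\section{Final comments}
Our proof uses differential forms, and it does not give the identities in Chow groups. It also does not decide which potentials are non-zero. The examples after Proposition \ref{holo} are non-zero and depend on several variables. For $k\geq2$ in Corollary \ref{siegel}, holomorphic two-forms force many classes of positive genus to vanish, and we make no claim of non-vanishing there. Finally, we have allowed the curve to degenerate but not the abelian variety. The corresponding question over a toroidal compactification of the base, raised in \cite{Ob}, is not treated here.

\begin{thebibliography}{BCOV}
\bibitem[ABK]{ABK} M. Aganagic, V. Bouchard, A. Klemm, \emph{Topological strings and (almost) modular forms}, Comm. Math. Phys. 277 (2008).
\bibitem[BF]{BF} K. Behrend, B. Fantechi, \emph{The intrinsic normal cone}, Invent. Math. 128 (1997).
\bibitem[BCOV]{BCOV} M. Bershadsky, S. Cecotti, H. Ooguri, C. Vafa, \emph{Kodaira--Spencer theory of gravity and exact results for quantum string amplitudes}, Comm. Math. Phys. 165 (1994).
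\bibitem[Bor]{Bor} R. Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. 132 (1998).
\bibitem[Bra]{Bra} R. Branchereau, \emph{The Kudla--Millson form via the Mathai--Quillen formalism}, Canad. J. Math. 76 (2024).
\bibitem[BOPY]{BOPY} J. Bryan, G. Oberdieck, R. Pandharipande, Q. Yin, \emph{Curve counting on abelian surfaces and threefolds}, Algebr. Geom. 5 (2018).
\bibitem[CMR]{CMR} S. Cordes, G. Moore, S. Ramgoolam, \emph{Lectures on 2D Yang--Mills theory, equivariant cohomology and topological field theories}, arXiv:hep-th/9411210.
\bibitem[Dij]{Dij} R. Dijkgraaf, \emph{Mirror symmetry and elliptic curves}, in: The moduli space of curves, Progr. Math. 129, Birkh\"auser, 1995.
\bibitem[EGT]{EGT} P. Engel, F. Greer, S. Tayou, \emph{Mixed mock modularity of special divisors}, arXiv preprint, 2023.
\bibitem[Fay]{Fay} J. Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.
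\bibitem[Ful]{Ful} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.
\bibitem[FM]{FM} J. Funke, J. Millson, \emph{Boundary behaviour of special cohomology classes arising from the Weil representation}, J. Inst. Math. Jussieu 12 (2013).
\bibitem[Gar]{Gar} L. Garc\'ia, \emph{Superconnections, theta series, and period domains}, Adv. Math. 329 (2018).
\bibitem[GGI]{GGI} L. Garc\'ia, F. Greer, A. Iribar L\'opez, \emph{Symplectic Noether--Lefschetz modularity}, arXiv:2611.37860.
\bibitem[GPR]{GPR} A. Giveon, M. Porrati, E. Rabinovici, \emph{Target space duality in string theory}, Phys. Rep. 244 (1994).
\bibitem[GLO]{GLO} V. Golyshev, V. Lunts, D. Orlov, \emph{Mirror symmetry for abelian varieties}, J. Algebraic Geom. 10 (2001).
\bibitem[GL]{GL} F. Greer, C. Lian, \emph{Modularity of $d$-elliptic loci with level structure}, with an appendix by N. Sweeting, arXiv preprint, 2024.
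\bibitem[KZ]{KZ} M. Kaneko, D. Zagier, \emph{A generalized Jacobi theta function and quasimodular forms}, in: The moduli space of curves, Progr. Math. 129, Birkh\"auser, 1995.
\bibitem[KM]{KM} S. Kudla, J. Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).
\bibitem[MQ]{MQ} V. Mathai, D. Quillen, \emph{Superconnections, Thom classes, and equivariant differential forms}, Topology 25 (1986).
\bibitem[Ob]{Ob} G. Oberdieck, \emph{Gromov--Witten theory of abelian varieties in families and modular forms}, arXiv:2608.16737.
\bibitem[OP]{OP} G. Oberdieck, A. Pixton, \emph{Holomorphic anomaly equations and the Igusa cusp form conjecture}, Invent. Math. 213 (2018).
\bibitem[OkP]{OkP} A. Okounkov, R. Pandharipande, \emph{Virasoro constraints for target curves}, Invent. Math. 163 (2006).
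\bibitem[Orl]{Orl} D. Orlov, \emph{Derived categories of coherent sheaves on abelian varieties and equivalences between them}, Izv. Math. 66 (2002).
\bibitem[Pol]{Pol} A. Polishchuk, \emph{Symplectic biextensions and a generalization of the Fourier--Mukai transform}, Math. Res. Lett. 3 (1996).
\bibitem[Yao]{Yao} H. Yao, \emph{Cohomological modularity of Noether--Lefschetz cycles on $\mathcal A_g(N)$}, arXiv:2611.37619.
\end{thebibliography}
\end{document}
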